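\documentclass[preprint,12pt]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\dashv$}}{\end{proof}}

\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\trcl}{trcl}
\DeclareMathOperator{\Coll}{Coll}
\newcommand{\ZFC}{\ensuremath{\mathsf{ZFC}}}
\newcommand{\CH}{\ensuremath{\mathsf{CH}}}
\newcommand{\PFA}{\ensuremath{\mathsf{PFA}}}
\newcommand{\MM}{\ensuremath{\mathsf{MM}}}
\newcommand{\MP}{\ensuremath{\mathsf{MP}}}
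\newcommand{\UR}{\ensuremath{\mathsf{UR}}}
\newcommand{\ITP}{\ensuremath{\mathsf{ITP}}}
\newcommand{\ISP}{\ensuremath{\mathsf{ISP}}}

\begin{document}

\begin{frontmatter}
\title{Recovering supercompactness from its combinatorial essence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $\ISP(\kappa)$ holds and some inner model with fewer than $\kappa$ reals is correct about stationary sets of countable sets, then $\kappa$ is supercompact in an inner model.
It follows that, under \CH, some proper forcing forces \PFA\ if and only if some proper forcing forces that there is a supercompact cardinal, and that \PFA\ together with the maximality principle for proper forcing yields an inner model with a supercompact cardinal.
In the other direction, we show that a standard iteration of semiproper forcings can force Martin's maximum although its length is not supercompact.
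\end{abstract}
\end{frontmatter}

\section{Introduction}
If $\omega_2$ has the tree property, then it is weakly compact in $L$, see~\cite{mitchell}.
The large cardinal behind the tree property can therefore always be found again.
Wei\ss~\cite{weiss} isolated principles $\ITP(\kappa)$ and $\ISP(\kappa)$ that are related to supercompactness as the tree property is to weak compactness, and Viale and Wei\ss~\cite{joint} proved that \PFA\ implies $\ISP(\omega_2)$.
One would like to recover a supercompact cardinal from these principles, but no model is known that could play the role of $L$.
The lower bounds for \PFA\ in~\cite{jsss} and~\cite{lsa} lie below a Woodin limit of Woodin cardinals, and by~\cite{bls} the failure of square alone cannot reach that far.

The results that come closer to supercompactness concern particular forcing extensions.
Neeman~\cite{neeman} treated proper extensions of fine structural models.
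Viale and Wei\ss\ considered forcings that turn an inaccessible cardinal $\kappa$ into $\omega_2$ and have the $\kappa$-covering and $\kappa$-approximation properties of~\cite{hamkins.approx}, as all standard iterations of length $\kappa$ do.
They showed that if such a forcing forces \PFA, then $\kappa$ is strongly compact, and that $\kappa$ is supercompact if the forcing is also proper.
The approximation property places the branches supplied by \ISP\ in the ground model, so that no model has to be constructed.

Here we construct the model.
We start from an inner model that has fewer than $\kappa$ reals and whose stationary sets of countable sets are really stationary, and we adjoin all sets that it approximates.
Theorem~\ref{theorem.main} says that under $\ISP(\kappa)$ the result is a model of \ZFC\ in which $\kappa$ is supercompact.
Inaccessibility, $\kappa$-covering, and $\kappa$-approximation are not assumed, and neither is it assumed that the universe is a forcing extension.
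Thus no proper forcing whatsoever can produce \PFA\ over a model of \CH\ from less consistency strength than a supercompact cardinal.
We also obtain supercompact lower bounds for two known strengthenings of \PFA.
Finally, Theorem~\ref{theorem.semiproper} shows that properness cannot be weakened to semiproperness, either in Theorem~\ref{theorem.main} or in the theorem of Viale and Wei\ss.
The consistency strength of \PFA\ alone is not determined here.

\subsection*{Notation}
We write $P_\kappa X$ for the set of subsets of $X$ of size less than $\kappa$, $\otp a$ for the order type of $a$, and $\cof \omega$ for the class of ordinals of cofinality $\omega$.
The theory $\ZFC^-$ is \ZFC\ without the power set axiom, with choice stated as the well-ordering principle.
\MM\ is Martin's maximum.
A \emph{standard iteration of length $\kappa$} is the direct limit of an iteration $\langle \mathbb{P}_\xi \mid \xi < \kappa \rangle$ that takes direct limits on a stationary set and satisfies $|\mathbb{P}_\xi| < \kappa$ for all $\xi < \kappa$.

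Throughout sections~\ref{sect.guessing} and~\ref{sect.model}, $V \subset W$ are transitive models of \ZFC\ with the same ordinals, and $W$ satisfies \ZFC\ in the language with a predicate for $V$.
We work in $W$, where $\kappa$ is regular and uncountable.
For regular $\theta > \kappa$ we regard $H_\theta$ as the structure $\langle H_\theta, \in, V \cap H_\theta, \kappa \rangle$ and set
\begin{equation*}
	P'_\kappa H_\theta := \{ M \in P_\kappa H_\theta \mid M \prec H_\theta,\ M \cap \kappa \in \kappa \}.
\end{equation*}
This set is club.
If $M \in P'_\kappa H_\theta$, then every element of $M$ of size less than $\kappa$ is a subset of $M$.

\section{Guessing the sets of an inner model}\label{sect.guessing}
We recall the principles of~\cite{weiss}.
A \emph{$P_\kappa X$-list} is a sequence $\langle d_a \mid a \in P_\kappa X \rangle$ with $d_a \subset a$.
It is \emph{thin} if, for club many $c$, there are fewer than $\kappa$ sets of the form $d_a \cap c$ with $c \subset a$.
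It is \emph{slender} if, for all large $\chi$, club many $M \in P_\kappa H_\chi$ contain $d_{M \cap X} \cap b$ whenever $b \in M$ is a countable subset of $X$.
A set $d \subset X$ is an \emph{ineffable branch} if $d_a = d \cap a$ for stationarily many $a$.
The principle $\ITP(\kappa)$ says that all thin lists have ineffable branches, and $\ISP(\kappa)$ says that all slender lists do.
Here $X$ ranges over all sets of size at least $\kappa$.

\begin{definition}
	The pair $(V,W)$ is called \emph{proper} if for all $X \in V$, every $S \in V$ that is a stationary subset of $P_{\omega_1} X$ in $V$ is a stationary subset of $P_{\omega_1} X$ in $W$.
	It has the \emph{$\kappa$-covering property} if every subset of $V$ of size less than $\kappa$ is contained in an element of $V$ of size less than $\kappa$.
\end{definition}

If $W$ is an extension of $V$ by a proper forcing, then $(V,W)$ is proper.
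We will use only the following two consequences of properness.
\begin{enumerate}
	\item[(P1)] Every countable subset of $V$ is contained in a set that is countable in $V$.
		In particular $V$ and $W$ agree about $\omega_1$ and about $\cof \omega$.
	\item[(P2)] If $\cf \delta > \omega$ and $S \subset \delta \cap \cof \omega$ is stationary in $\delta$ in the sense of $V$, then $S$ is stationary in $\delta$.
\end{enumerate}
For (P2), consider the countable subsets of $\delta$ whose supremum lies in $S$.

The next definition is a restriction of the notion of a guessing model from~\cite{joint}.

\begin{definition}
	A model $M \in P'_\kappa H_\theta$ is called \emph{$V$-guessing} if for every $z \in M \cap V$ and every $A \in V$ with $A \subset z$ there is $e \in M$ such that $e \cap M = A \cap M$.
\end{definition}

We then say that $e$ \emph{guesses} $A$.
Replacing $e$ by $e \cap z$, we may always assume $e \subset z$.
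The proof of the following proposition adapts~\cite[Proposition~3.2 and Lemma~6.1]{joint}.

\begin{proposition}\label{prop.guessing}
	Suppose $(V,W)$ is proper and one of the following holds.
	\begin{enumerate}
		\item[(a)] $\ISP(\kappa)$ holds and $(2^\omega)^V < \kappa$.
		\item[(b)] $\ITP(\kappa)$ holds, $\kappa$ is inaccessible in $V$, and $(V,W)$ has the $\kappa$-covering property.
	\end{enumerate}
	Then $\kappa \geq \omega_2$, and for every regular $\theta > \kappa$ the $V$-guessing models are stationary in $P_\kappa H_\theta$.
\end{proposition}
\begin{proof}
	We have $\kappa \geq \omega_2$ because $\omega_1^V = \omega_1$.
	Suppose $C \subset P'_\kappa H_\theta$ is a club that contains no $V$-guessing model.
	For $M \in C$ choose $z_M \in M \cap V$ and a set $A_M \subset z_M$ in $V$ that is not guessed by any element of $M$.
	Let $d_M := A_M \cap M$ for $M \in C$, and let $d_a := \emptyset$ for all other $a \in P_\kappa H_\theta$.

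	In case (a) this list is slender.
	To see this, let $M \in C$ and let $b \in M$ be countable.
	By (P1) and elementarity there is $c \in M \cap V$ that is countable in $V$ and contains $b \cap V$.
	The set of subsets of $c$ that lie in $V$ is an element of $M$ of size less than $\kappa$, so it is a subset of $M$.
	Thus $A_M \cap c \in M$, and therefore $d_M \cap b = A_M \cap c \cap b \in M$.
	As every countable subset of $H_\theta$ is an element of $H_\theta$, the club of all $M' \in P_\kappa H_\chi$ with $M' \cap H_\theta \in C$ witnesses slenderness.

	In case (b) the list is thin.
	For given $c \in P_\kappa H_\theta$, let $c' \in V$ be a set of size less than $\kappa$ that contains $c \cap V$.
	If $c \subset M \in C$, then $d_M \cap c$ is determined by $A_M \cap c'$, and $c'$ has fewer than $\kappa$ subsets in $V$.

	So in either case there are $d$ and a stationary $S \subset C$ such that $d_M = d \cap M$ for all $M \in S$.
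	By Fodor's lemma we may assume $z_M = z$ for a fixed $z$ and all $M \in S$.
	Then $d \subset z$, so $d \in H_\theta$, and there is $M \in S$ with $d \in M$.
	But then $d$ guesses $A_M$, a contradiction.
\end{proof}

\begin{remark}\label{remark.inaccessible}
	If $M$ is $V$-guessing and $\nu \in M \cap \kappa$, then every $A \subset \nu$ in $V$ belongs to $M$, since $A = e \cap \nu$ for any $e$ that guesses $A$.
	So $(2^\nu)^V < \kappa$.
	Hence $\kappa$ is inaccessible in $V$ as soon as the $V$-guessing models are stationary in $P_\kappa H_\theta$ for a single $\theta$.
\end{remark}

The next lemma reads off a model from its supremum, as Solovay~\cite{solovay} did for supercompactness measures.
The use of this method for pulling back \ISP\ from a proper extension comes from~\cite[Section~6]{joint}, where the idea is attributed to Magidor.
We give the proof to make clear that it needs no approximation property.

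\begin{lemma}\label{lemma.trace}
	Suppose $(V,W)$ is proper, $\kappa \geq \omega_2$, and $M \in P'_\kappa H_\theta$ is $V$-guessing.
	Then $M \cap \lambda \in V$ for every regular $\lambda \geq \kappa$ in $M$.
\end{lemma}
\begin{proof}
	We first show that $M$ is closed under countable suprema.
	\begin{claim}\label{claim.closed}
		If $\gamma \leq \lambda$ is a limit point of $M \cap \lambda$ and $\cf \gamma = \omega$, then $\gamma \in M$.
	\end{claim}
	\begin{claimproof}
		By (P1) there is a countable $c \subset \gamma$ in $V$ such that $c \cap M$ is cofinal in $\gamma$.
		Let $e \subset \lambda$ in $M$ guess $c$.
		Since $\omega_1 \subset M$ and $e \cap M$ is countable, $e$ is countable.
		So $e = e \cap M = c \cap M$, and $\gamma = \sup e \in M$.
	\end{claimproof}

	Let $\delta := \sup (M \cap \lambda)$.
	Then $\delta < \lambda$ and $\delta \notin M$, so $\cf \delta > \omega$ by the claim.
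	By (P2) and elementarity, $M \cap V$ contains a partition $\langle S_\xi \mid \xi < \lambda \rangle$ of $\lambda \cap \cof \omega$ into stationary sets.
	It suffices to prove
	\begin{equation}\label{eq.solovay}
		M \cap \lambda = \{ \xi < \lambda \mid V \models \text{$S_\xi \cap \delta$ is stationary in $\delta$} \}.
	\end{equation}

	Suppose $\xi$ belongs to the right side.
	By (P2), $S_\xi$ contains a limit point $\gamma < \delta$ of $M \cap \lambda$.
	By Claim~\ref{claim.closed} we have $\gamma \in M$, and so $\xi \in M$.

	Conversely let $\xi \in M \cap \lambda$, and let $C \in V$ be club in $\delta$.
	By Claim~\ref{claim.closed}, $C \cap M$ is cofinal in $\delta$.
	Let $e \subset \lambda$ in $M$ guess $C$.
	No ordinal in $M \cap \lambda$ bounds $e$, so $e$ is unbounded in $\lambda$.
	As $S_\xi$ is stationary, some $\gamma \in S_\xi \cap M$ is a limit point of $e$.
	Since $\cf \gamma = \omega$, the set $e \cap M \cap \gamma$ is cofinal in $\gamma$.
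	It is a subset of $C$, so $\gamma \in C \cap S_\xi$.
	This proves~(\ref{eq.solovay}).
\end{proof}

\section{The corresponding inner model}\label{sect.model}
The sets that do the guessing need not belong to $V$.
We now adjoin all of them.

\begin{definition}\label{def.N}
	A set $E \subset V$ is called \emph{approximated} if $E \cap z \in V$ for all $z \in V$ of size less than $\kappa$.
	A \emph{code} for a set $x$ is a pair $\langle \nu, E \rangle$ such that $\nu$ is an ordinal, $E \subset \nu \times \nu$, and $\langle \nu, E \rangle$ is isomorphic to $\langle \trcl \{x\}, \in \rangle$.
	For regular $\lambda \geq \kappa$ we let
	\begin{equation*}
		N(\lambda) := \{ x \mid \text{$x$ has a code $\langle \nu, E \rangle$ with $\nu < \lambda$ and $E$ approximated} \}.
	\end{equation*}
	The union $N$ of the sets $N(\lambda)$ is called the \emph{$\kappa$-completion of $V$}.
\end{definition}

Clearly $V \subset N$ and $N(\kappa) = H_\kappa^V$.
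Nothing in the definition suggests that $N$ satisfies the power set axiom, for the approximated subsets of an ordinal need not come with an approximated enumeration.
The point of the next lemma is that the transitive collapse of a $V$-guessing model turns $N$ into an initial segment of $V$, from which $N$ inherits the axioms.

\begin{lemma}\label{lemma.collapse}
	Suppose $(V,W)$ is proper and $\kappa \geq \omega_2$.
	Let $\lambda \geq \kappa$ and $\theta > 2^\lambda$ be regular, and let $M \in P'_\kappa H_\theta$ be $V$-guessing with $\lambda \in M$.
	Let $\pi: H \to M$ be the inverse of the transitive collapse, and write $\bar{\nu} := \pi^{-1}(\nu)$ for ordinals $\nu \in M$.
	\begin{enumerate}
		\item[(i)] If $\nu \in M$, $\nu \leq \lambda$, and $E \subset \bar{\nu} \times \bar{\nu}$, then $E \in V$ if and only if $E \in H$ and $\pi(E)$ is approximated.
		\item[(ii)] $\bar{\lambda}$ is regular in $V$, and $\pi^{-1}(N(\lambda)) = H^V_{\bar{\lambda}}$.
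	\end{enumerate}
\end{lemma}
\begin{proof}
	By Lemma~\ref{lemma.trace} we have $M \cap \lambda \in V$.
	Its increasing enumeration is $\pi \restriction \bar{\lambda}$, so $\pi \restriction \bar{\lambda} \in V$.

	For (i), suppose first $E \in V$.
	Then $\pi'' E$ is a subset of $\nu \times \nu$ that lies in $V$.
	Let $e \subset \nu \times \nu$ in $M$ guess it.
	Then $e \cap M = \pi'' E$, so $E = \pi^{-1}(e) \in H$.
	If $z \in M \cap V$ has size less than $\kappa$, then $z \subset M$, and thus $e \cap z = (\pi'' E) \cap z \in V$.
	By elementarity $e \cap z \in V$ for all $z \in V \cap H_\theta$ of size less than $\kappa$.
	So $e$ is approximated.

	Suppose conversely that $E \in H$ and $\pi(E)$ is approximated.
	The set $z := (M \cap \nu) \times (M \cap \nu)$ is in $V$ and has size less than $\kappa$.
	Therefore $\pi'' E = \pi(E) \cap z \in V$, and so $E \in V$.

	For (ii), note that $\bar{\lambda}$ is regular in $H$.
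	By (i), any function in $V$ from a smaller ordinal into $\bar{\lambda}$ belongs to $H$, so $\bar{\lambda}$ is regular in $V$.
	The set $N(\lambda)$ is an element of $H_\theta$ that is definable from $\lambda$, so it lies in $M$.
	By elementarity, $x \in \pi^{-1}(N(\lambda))$ if and only if $x$ has a code $\langle \bar{\nu}, E \rangle \in H$ such that $\bar{\nu} < \bar{\lambda}$ and $\pi(E)$ is approximated.
	Here we use that $H$ is a transitive model of $\ZFC^-$ and hence contains the sets coded by its elements.
	By (i) this condition says that $x$ has a code $\langle \bar{\nu}, E \rangle \in V$ with $\bar{\nu} < \bar{\lambda}$, that is, $x \in H^V_{\bar{\lambda}}$.
\end{proof}

\begin{theorem}\label{theorem.main}
	Suppose $(V,W)$ is proper, $(2^\omega)^V < \kappa$, and $\ISP(\kappa)$ holds in $W$.
	Then the $\kappa$-completion $N$ of $V$ is an inner model of \ZFC, $H_\kappa^N = H_\kappa^V$, and $\kappa$ is supercompact in $N$.

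	The same conclusion holds if $(V,W)$ is proper and has the $\kappa$-covering property, $\kappa$ is inaccessible in $V$, and $\ITP(\kappa)$ holds in $W$.
\end{theorem}
\begin{proof}
	Given a regular $\lambda \geq \kappa$, let $\mu := (2^\lambda)^+$ and $\theta := (2^\mu)^+$.
	By Proposition~\ref{prop.guessing} there is a $V$-guessing $M \in P'_\kappa H_\theta$ that contains $\lambda$, $\mu$, and any further prescribed element of $H_\theta$.
	Lemma~\ref{lemma.collapse} applies to $M$ both at $\lambda$ and at $\mu$, and we use its notation.
	In particular
	\begin{equation*}
		\sigma := \pi \restriction H^V_{\bar{\lambda}} : H^V_{\bar{\lambda}} \to N(\lambda)
	\end{equation*}
	is elementary.

	\begin{claim}\label{claim.levels}
		$N(\lambda)$ is a transitive model of $\ZFC^-$.
		If $\nu < \lambda$ and $E \subset \nu \times \nu$, then $E \in N(\lambda)$ if and only if $E$ is approximated.
	\end{claim}
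	\begin{claimproof}
		The first statement is true of $H^V_{\bar{\lambda}}$, so it is true of its image under $\pi$.
		If the second statement had a counterexample, it would have one with $\nu, E \in M$.
		But for these Lemma~\ref{lemma.collapse} shows that both conditions are equivalent to $\pi^{-1}(E) \in V$.
	\end{claimproof}

	\begin{claim}\label{claim.power}
		$N(\lambda) \in N(\mu)$.
	\end{claim}
	\begin{claimproof}
		Suppose $(2^{\bar{\lambda}})^V \geq \bar{\mu}$.
		Then there is $E \subset \bar{\mu} \times \bar{\lambda}$ in $V$ whose $\bar{\mu}$ many sections are pairwise distinct.
		By Lemma~\ref{lemma.collapse}(i) we have $E \in H$, which is impossible since $H \models 2^{\bar{\lambda}} < \bar{\mu}$.
		So $(2^{\bar{\lambda}})^V < \bar{\mu}$, and hence $H^V_{\bar{\lambda}} \in H^V_{\bar{\mu}}$.
		Now apply $\pi$.
	\end{claimproof}

	These two claims hold for all regular $\lambda \geq \kappa$.
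	By Claim~\ref{claim.levels}, $N$ is an increasing union of transitive models of $\ZFC^-$.
	It is thus transitive and closed under the G\"odel operations, and it contains a well-ordering of each of its elements.
	Every subset of $N$ is contained in some $N(\lambda)$, which is an element of $N$ by Claim~\ref{claim.power}.
	So $N$ is an inner model of \ZFC\ by~\cite[Theorem~13.9]{jech}.
	By Claim~\ref{claim.levels}, the codes in $N$ are exactly the approximated ones.
	Therefore $H_\lambda^N = N(\lambda)$ for all regular $\lambda \geq \kappa$, and in particular $H_\kappa^N = H_\kappa^V$.

	\begin{claim}\label{claim.embedding}
		$\sigma \in N$.
	\end{claim}
	\begin{claimproof}
		By Claim~\ref{claim.power} and elementarity, $M \cap N(\mu)$ contains a bijection $f: \rho \to N(\lambda)$ with $\rho < \mu$.
		By Lemma~\ref{lemma.trace} we have $M \cap \rho \in V$, so that $M \cap N(\lambda) = f''(M \cap \rho) \in N$.
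		The map $\sigma$ is the inverse of the transitive collapse of this set.
	\end{claimproof}

	We finish with Magidor's argument from~\cite{magidor}.
	Let $\nu \geq \kappa$, let $\lambda > 2^{2^\nu}$ be regular, and choose $M$ as above with $\nu \in M$.
	The critical point of $\sigma$ is $\bar{\kappa} = M \cap \kappa$, and $\sigma(\bar{\kappa}) = \kappa$.
	By the choice of $\lambda$, the model $N(\lambda)$ contains the power set of $P_\kappa \nu$ as computed in $N$.
	So $H^V_{\bar{\lambda}}$ contains the power set of $P_{\bar{\kappa}} \bar{\nu}$ as computed in $V$.
	Let
	\begin{equation*}
		U := \{ X \in V \mid X \subset (P_{\bar{\kappa}} \bar{\nu})^V,\ \sigma'' \bar{\nu} \in \sigma(X) \}.
	\end{equation*}
	By Claim~\ref{claim.embedding} we have $U \in N$.
	Since $U$ is a subset of the transitive set $H$, which has size less than $\kappa$, we get $U \in H^N_\kappa \subset V$ and hence $U \in H^V_{\bar{\lambda}}$.
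	As $\sigma'' \bar{\nu} \in (P_\kappa \nu)^N$, the usual verification shows that $U$ is a normal fine $\bar{\kappa}$-complete ultrafilter on $P_{\bar{\kappa}} \bar{\nu}$ in $H^V_{\bar{\lambda}}$.
	Thus $\sigma(U)$ is a normal fine $\kappa$-complete ultrafilter on $P_\kappa \nu$ in $N(\lambda) = H^N_\lambda$, and so also in $N$.
\end{proof}

\section{Consistency results}\label{sect.consistency}
We now let $V$ denote the universe again.
Recall that \PFA\ implies $\ISP(\omega_2)$ by~\cite[Theorem~4.8]{joint}, and that by Baumgartner's theorem \PFA\ can be forced by a proper forcing whenever there is a supercompact cardinal, see~\cite[Chapter~31]{jech}.

\begin{theorem}\label{theorem.CH}
	Suppose \CH\ holds.
	Then the following are equivalent.
	\begin{enumerate}
		\item[(1)] Some proper forcing forces \PFA.
		\item[(2)] Some proper forcing forces $\ISP(\omega_2)$.
		\item[(3)] Some proper forcing forces that there is a supercompact cardinal.
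	\end{enumerate}
\end{theorem}
\begin{proof}
	By the results just quoted, (1) implies (2), and (3) implies (1) because a two step iteration of proper forcings is proper.

	Let $\mathbb{B}$ be a proper complete Boolean algebra that witnesses (2), let $G \subset \mathbb{B}$ be generic, and let $\kappa := \omega_2^{V[G]}$.
	Then $(2^\omega)^V = \omega_1 < \kappa$.
	By Theorem~\ref{theorem.main} there is a model $N$ of \ZFC\ with $V \subset N \subset V[G]$ in which $\kappa$ is supercompact.
	By the intermediate model theorem~\cite[Lemma~15.43]{jech}, $N = V[G \cap \mathbb{A}]$ for a complete subalgebra $\mathbb{A}$ of $\mathbb{B}$.
	The algebra $\mathbb{A}$ is proper, and its restriction to a condition that forces $\kappa$ to be supercompact witnesses (3).
\end{proof}

By the uniform definability of ground models, due to Laver~\cite{laver} and Woodin, the following is a sentence in the language of set theory.
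\begin{enumerate}
	\item[$(\ast)$] The universe is an extension of a model of \CH\ by a proper set forcing.
\end{enumerate}
It is forced by $\Coll(\omega_1, 2^\omega)$, and it remains true after any further proper forcing.

\begin{corollary}\label{cor.equiconsistent}
	If $\ISP(\omega_2)$ and $(\ast)$ hold, then $\omega_2$ is supercompact in an inner model.
	The theories $\ZFC + \PFA + (\ast)$, $\ZFC + \ISP(\omega_2) + (\ast)$, and \ZFC\ + ``there is a supercompact cardinal'' are equiconsistent.
\end{corollary}
\begin{proof}
	The first statement follows from Theorem~\ref{theorem.main}.
	Given a supercompact cardinal, force with $\Coll(\omega_1, 2^\omega)$, which preserves it, and then with Baumgartner's iteration.
	The resulting model satisfies $\PFA + (\ast)$.
\end{proof}

Thus the large cardinal assumption from which $\ISP(\omega_2)$ was obtained in~\cite{weiss} is optimal for every proper forcing over a model of \CH.
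The theorem also applies when the ground model already satisfies \PFA.

\begin{corollary}
	Suppose \PFA\ holds in $V$ and in an extension $W$ of $V$ by a proper forcing.
	If $W$ contains a subset of $\omega_1$ that is not in $V$, then $\omega_2^W$ is supercompact in an inner model of $W$.
\end{corollary}
\begin{proof}
	Caicedo and Veli\v{c}kovi\'c~\cite{cv} showed that two models $V \subset W$ of the bounded proper forcing axiom with the same $\omega_2$ have the same subsets of $\omega_1$.
	So $\omega_2^V < \omega_2^W$.
	Since \PFA\ implies $2^\omega = \omega_2$, Theorem~\ref{theorem.main} applies with $\kappa = \omega_2^W$.
\end{proof}

We turn to two principles that have been studied for independent reasons.
The \emph{maximality principle for proper forcing}, $\MP(\text{proper})$, is a variant of the principles of Stavi and V\"a\"an\"anen~\cite{sv} and Hamkins~\cite{hamkins.mp}.
It is the scheme asserting, for each sentence $\varphi$ without parameters, that if some proper forcing forces ``every proper forcing forces $\varphi$,'' then $\varphi$ is true.
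That such principles produce ground models with prescribed properties is the theme of the recurrence axioms of Fuchino and Usuba~\cite{fu}.

\begin{corollary}\label{cor.MP}
	If \PFA\ and $\MP(\text{\rm proper})$ hold, then $\omega_2$ is supercompact in an inner model.
\end{corollary}
\begin{proof}
	$\MP(\text{proper})$ implies $(\ast)$, so Corollary~\ref{cor.equiconsistent} applies.
\end{proof}

By itself $\MP(\text{proper})$ is equiconsistent with \ZFC.
For given finitely many sentences, pass to a proper extension in which as many of them as possible are forced by every proper forcing.
The corresponding instances of the scheme then hold in all further proper extensions.
The same argument shows that $\PFA + \MP(\text{proper})$ is consistent relative to a proper class of supercompact cardinals.

The \emph{unbounded resurrection axiom} $\UR(\text{proper})$ of Tsaprounis~\cite{tsaprounis} says the following.
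For every cardinal $\beta > \max\{\omega_2, 2^\omega\}$ and every proper $\mathbb{Q} \in H_\beta$ there is a name $\dot{\mathbb{R}}$ for a proper forcing such that in the extension $W$ by $\mathbb{Q} * \dot{\mathbb{R}}$ there are a cardinal $\beta'$ and an elementary $j: H_\beta^V \to H_{\beta'}^W$ whose critical point is $\max\{\omega_2, 2^\omega\}^V$ and is sent above $\beta$.
He showed that this axiom implies \PFA\ and is consistent relative to an extendible cardinal.

\begin{corollary}
	If $\UR(\text{\rm proper})$ holds, then there is a transitive set model of \ZFC\ with a supercompact cardinal.
\end{corollary}
\begin{proof}
	Let $\beta$ be an uncountable strong limit cardinal, let $\mathbb{Q} := \Coll(\omega_1, 2^\omega)$, and take $W$ and $j$ as in the axiom.
	Then $(V,W)$ is proper, and $\kappa := \omega_2^W > (2^\omega)^V$.
	Since $H_\beta^V$ satisfies $\ISP(\omega_2)$, so does $H_{\beta'}^W$.
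	For $\theta := (\kappa^+)^W$, the proof of Proposition~\ref{prop.guessing} refers to $V$ only through the set $V \cap H_\theta^W$, so it can be carried out in $H_{\beta'}^W$.
	By Remark~\ref{remark.inaccessible}, $\kappa$ is inaccessible in $V$.

	So $V$ has an inaccessible cardinal $\iota$.
	Repeat the construction with $\beta > \iota$.
	Then $j(\iota)$ is inaccessible in $W$, and $W_{j(\iota)}$ satisfies \PFA.
	Theorem~\ref{theorem.main}, applied to the pair $(V_{j(\iota)}, W_{j(\iota)})$, gives a transitive set model of \ZFC\ with a supercompact cardinal in $W$.
	By Shoenfield absoluteness there is such a model in $V$.
\end{proof}

\section{The failure for semiproper forcing}\label{sect.semiproper}
For standard iterations that are not proper, such as the iteration of~\cite{fms} that forces \MM, the argument of~\cite{joint} yields only a strongly compact cardinal.
An observation of Sakai reported there shows that the proof for proper forcings does not carry over.
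We show that the conclusion does not carry over either.

\begin{theorem}\label{theorem.semiproper}
	Suppose $\kappa$ is the least cardinal that carries a normal measure concentrating on supercompact cardinals.
	Then $\kappa$ is not $2^\kappa$-supercompact, but there is a semiproper standard iteration of length $\kappa$ that forces \MM\ and $\kappa = \omega_2$.
\end{theorem}

Such a cardinal exists if there is an extendible cardinal, see~\cite[Section~23]{kanamori}.
Standard iterations have the $\kappa$-approximation property by~\cite[Lemma~5.2]{joint}, so the $\kappa$-completion of $V$ in this extension is $V$ itself.
Hence Theorem~\ref{theorem.main} fails for semiproper extensions.

For the rest of the section, fix $\kappa$ as in the theorem and a normal measure $D$ on $\kappa$ that concentrates on supercompact cardinals.
For $\gamma < \kappa$ let $s(\gamma)$ be the least supercompact cardinal above $\gamma$.
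Call $\alpha < \kappa$ \emph{good} if it is a supercompact limit of supercompact cardinals.
The set of good cardinals is in $D$.

Let $\langle \mathbb{P}_\xi \mid \xi \leq \kappa \rangle$ be the following iteration with revised countable support.
At stage $\xi$ we force with the lottery sum of all semiproper forcings of rank less than $s(|\mathbb{P}_\xi|)$, and then collapse the power set of the iteration so far to $\omega_1$ with countable conditions.
The use of lottery sums in place of a Laver function goes back to Hamkins~\cite{hamkins.lottery} and Apter~\cite{apter}.
By Shelah's iteration theorem~\cite[Chapter~X]{shelah.book}, the iteration and its tails are semiproper.
If $\alpha \leq \kappa$ is an inaccessible limit of supercompact cardinals, then $\mathbb{P}_\xi \in V_\alpha$ for all $\xi < \alpha$, and $\mathbb{P}_\alpha$ is their direct limit, which we regard as a subset of $V_\alpha$.
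So $\mathbb{P}_\kappa$ is a standard iteration, and it forces $\kappa = \omega_2$.

\begin{lemma}\label{lemma.dagger}
	If $\alpha$ is good, then $\mathbb{P}_\alpha$ forces that every forcing that preserves stationary subsets of $\omega_1$ is semiproper.
\end{lemma}
\begin{proof}
	By~\cite{shelah.spfa} the conclusion follows from the semiproper forcing axiom, so it suffices to see that $\mathbb{P}_\alpha$ forces this axiom.
	Let $\dot{\mathbb{R}}$ be a $\mathbb{P}_\alpha$-name for a semiproper forcing, and let $\lambda$ be a sufficiently large regular cardinal.
	Choose a $\lambda$-supercompactness embedding $i: V \to V'$ with critical point $\alpha$ such that $\alpha$ is not $\lambda$-supercompact in $V'$.
	No $\beta \in (\alpha, \lambda]$ is supercompact in $V'$, for otherwise $\alpha$ would be supercompact up to $\beta$ in $V'$, and hence supercompact there.
	So $\dot{\mathbb{R}}$ occurs in the lottery at stage $\alpha$ of $i(\mathbb{P}_\alpha)$.
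	Below the condition that selects it, the usual lifting argument from~\cite{fms} provides the required filter.
\end{proof}

We need the following theorem of Woodin, see~\cite[Chapter~2]{larson}.
A set $a$ of subsets of $X$ is called stationary if every function $f: X^{<\omega} \to X$ has a member of $a$ that is closed under it.
Suppose $\delta$ is a Woodin cardinal, $X \in V_\delta$, and $a$ is stationary.
If $g$ is generic for the full stationary tower of height $\delta$ below $a$, then in $V[g]$ there is an elementary embedding $i: V \to V^*$ such that $i'' X \in i(a)$ and $V^*$ is transitive and closed under sequences of length less than $\delta$.

The next lemma says that Magidor's characterization of supercompactness holds for $\kappa$ once a small forcing is allowed to supply the domain of the embedding.

\begin{lemma}\label{lemma.reflection}
	Let $\theta > \kappa$ be regular, $t \in H_\theta$, and $\gamma < \kappa$.
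	Then there are a good $\alpha > \gamma$ and a forcing $\mathbb{B} \in V_{s(\alpha)}$ with the following property.
	If $g \subset \mathbb{B}$ is generic, then in $V[g]$ there are a regular $\bar{\theta} < s(\alpha)$ and an elementary embedding
	\begin{equation*}
		\pi: H_{\bar{\theta}}^{V[g]} \to H_\theta^V
	\end{equation*}
	with critical point $\alpha$ such that $\pi(\alpha) = \kappa$ and $t \in \rng \pi$.
\end{lemma}
\begin{proof}
	We use a two step ultrapower, as in Menas' proof that a measurable limit of strongly compact cardinals is strongly compact~\cite{menas}.
	Let $j_0: V \to M_0$ be the ultrapower by $D$, and let $X := j_0(H_\theta)$.
	Then $X$ is transitive and $\theta \subset X$.
	In $M_0$, let $\kappa'$ be the least supercompact cardinal above $\kappa$, and let $k: M_0 \to M_1$ be an $|X|$-supercompactness embedding with critical point $\kappa'$.
	Set $j := k \circ j_0$.
	Then $M_1$ is closed under $\kappa$-sequences, and it contains $X$ and the elementary embedding $k \restriction X: X \to j(H_\theta)$.

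	In $M_1$ the cardinal $\kappa$ is a supercompact limit of supercompact cardinals, and the next supercompact cardinal is $k(\kappa')$, which is greater than $|X|$.
	So $M_1$ has a Woodin cardinal $\delta$ with $|X| < \delta < k(\kappa')$.
	By the elementarity of $j$, it suffices to show that in $M_1$ the conclusion holds for $j(\kappa)$, $j(\theta)$, and $j(t)$, with $\alpha = \kappa$.

	For $Z \prec X$ let $c_Z: Z \to \bar{Z}$ be the transitive collapse, and let $\theta_Z := \otp (Z \cap \theta)$.
	In $M_1$, let $a$ be the set of all $Z \prec X$ such that $\kappa, j_0(\kappa), j_0(t) \in Z$, $\theta_Z$ is a regular cardinal, and there is an elementary embedding $H_{\theta_Z} \to \bar{Z}$ that has critical point $c_Z(\kappa)$, sends it to $c_Z(j_0(\kappa))$, and has $c_Z(j_0(t))$ in its range.

	\begin{claim}
		$a$ is stationary in $M_1$.
	\end{claim}
	\begin{claimproof}
		Let $f: X^{<\omega} \to X$ be in $M_1$, and work in $V$.
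		Let $\chi$ be a sufficiently large limit ordinal.
		There is a supercompact cardinal below $\kappa$, so by~\cite{magidor} there are $\bar{\chi} < \kappa$ and an elementary $e: V_{\bar{\chi}} \to V_\chi$ whose range contains $f$, $X$, $\kappa$, $\theta$, $t$, and $j_0 \restriction H_\theta$.
		Let $Z := X \cap \rng e$.
		Then $Z \prec X$ is closed under $f$, $c_Z = e^{-1} \restriction Z$, and $\theta_Z = e^{-1}(\theta)$.

		Since the domain of $e$ is a rank initial segment of $V$, the ordinal $\theta_Z$ is a regular cardinal and $e^{-1}(H_\theta) = H_{\theta_Z}$.
		Thus $e^{-1}(j_0 \restriction H_\theta)$ is an embedding $H_{\theta_Z} \to \bar{Z}$ of the required kind.
		This embedding lies in $V_\kappa \subset M_1$, and $Z \in M_1$ because $|Z| < \kappa$.
		So $Z \in a$.
	\end{claimproof}

	In $M_1$, let $\mathbb{B}$ be the stationary tower of height $\delta$ below $a$.
	Let $g \subset \mathbb{B}$ be generic over $M_1$, and let $i: M_1 \to M^*$ be the associated embedding.
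	Then $i'' X \in i(a)$.
	The transitive collapse of $i'' X$ is $X$, and $\otp (i'' X \cap i(\theta)) = \theta$.
	So $\theta$ is regular in $M^*$, and $M^*$ contains an elementary $\pi_0: H_\theta^{M^*} \to X$ with critical point $\kappa$ such that $\pi_0(\kappa) = j_0(\kappa)$ and $j_0(t) \in \rng \pi_0$.
	As $\theta < \delta$, the closure of $M^*$ implies that $\theta$ is regular in $M_1[g]$ and that $H_\theta^{M^*} = H_\theta^{M_1[g]}$.
	Therefore $(k \restriction X) \circ \pi_0 \in M_1[g]$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem.semiproper}]
	Suppose $i: V \to V'$ were a $2^\kappa$-supercompactness embedding with critical point $\kappa$.
	Then $D \in V'$, and the supercompact cardinals below $\kappa$ are supercompact in $V'$.
	Since $\kappa < i(\kappa)$, this contradicts the minimality of $i(\kappa)$ in $V'$.

	It remains to show that $\mathbb{P}_\kappa$ forces \MM.
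	Suppose $p \in \mathbb{P}_\kappa$ forces that $\dot{\mathbb{Q}}$ preserves stationary subsets of $\omega_1$, that $\dot{\mathcal{D}}$ is an $\omega_1$-sequence of dense subsets of $\dot{\mathbb{Q}}$, and that no filter meets all of them.
	Let $t := \langle \langle \mathbb{P}_\xi \mid \xi < \kappa \rangle, \dot{\mathbb{Q}}, \dot{\mathcal{D}} \rangle$, let $\theta$ be regular and sufficiently large, and let $\gamma < \kappa$ be such that $p \in \mathbb{P}_\gamma$.
	Take $\alpha$ and $\mathbb{B}$ from Lemma~\ref{lemma.reflection}, and fix $\mathbb{B}$-names for $\bar{\theta}$ and $\pi$.
	Let $G_\alpha \subset \mathbb{P}_\alpha$ be generic with $p \in G_\alpha$.

	Consider any $g \subset \mathbb{B}$ that is generic over $V[G_\alpha]$, and the resulting $\pi \in V[g]$.
	Then $G_\alpha$ is generic over $V[g]$.
	Since $\pi(\alpha) = \kappa$, the cardinal $\alpha$ is inaccessible in $V[g]$, and $\pi$ is the identity on $V_\alpha^{V[g]}$.
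	So $V_\alpha^{V[g]} = V_\alpha$.
	Moreover every $x \subset V_\alpha$ in $V[g]$ equals $\pi(x) \cap V_\alpha$ and hence lies in $V$.
	This applies to nice $\mathbb{P}_\alpha$-names for subsets of $\omega_1$, so $V[G_\alpha][g]$ and $V[G_\alpha]$ have the same subsets of $\omega_1$.

	The first coordinate of $\pi^{-1}(t)$ is $\langle \mathbb{P}_\xi \mid \xi < \alpha \rangle$, so $\pi(\mathbb{P}_\alpha) = \mathbb{P}_\kappa$.
	Let $\bar{\mathbb{Q}}$ and $\bar{\mathcal{D}}$ be the interpretations by $G_\alpha$ of the other two coordinates.
	As $\pi(p) = p$, in
	\begin{equation*}
		H_{\bar{\theta}}^{V[g]}[G_\alpha] = H_{\bar{\theta}}^{V[G_\alpha][g]}
	\end{equation*}
	the forcing $\bar{\mathbb{Q}}$ preserves stationary subsets of $\omega_1$, and $\bar{\mathcal{D}}$ is an $\omega_1$-sequence of dense subsets of it.
	This structure contains every nice $\bar{\mathbb{Q}}$-name in $V[G_\alpha][g]$ for a subset of $\omega_1$.
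	So $\bar{\mathbb{Q}}$ preserves stationary subsets of $\omega_1$ over $V[G_\alpha][g]$.

	Since $g$ was arbitrary, in $V[G_\alpha]$ the two step iteration of $\mathbb{B}$ and $\bar{\mathbb{Q}}$ preserves stationary subsets of $\omega_1$.
	By Lemma~\ref{lemma.dagger} it is semiproper, and it may be taken to have rank less than $s(\alpha)$.
	So it occurs in the lottery at stage $\alpha$.
	Extend $G_\alpha$ to a generic $G \subset \mathbb{P}_\kappa$ that selects it, and let $g * h \in V[G]$ be the filter added for it.

	Because $\pi'' G_\alpha = G_\alpha \subset G$, in $V[G]$ the embedding $\pi$ lifts to
	\begin{equation*}
		\pi: H_{\bar{\theta}}^{V[g]}[G_\alpha] \to H_\theta^V[G].
	\end{equation*}
	The filter $h$ meets every set in $\bar{\mathcal{D}}$, and $\pi$ fixes $\omega_1$ and all countable ordinals.
	So $\pi'' h$ generates a filter on $\dot{\mathbb{Q}}^G$ that meets every set in $\dot{\mathcal{D}}^G$.
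	This contradicts $p \in G$.
\end{proof}

\section{Conclusion}
Theorem~\ref{theorem.main} reduces the problem of finding a supercompact cardinal under \PFA\ to that of finding an inner model that has only $\omega_1$ many reals and satisfies (P1) and (P2).
That model need not be assumed to have any large cardinals or any fine structure.

The reduction does not settle the consistency strength of \PFA, because \PFA\ does not imply that such a model exists.
Indeed, suppose \MM\ holds, and suppose an inner model satisfying (P1) and (P2) contains a sequence $\langle S_n \mid n < \omega \rangle$ of disjoint stationary subsets of $\omega_2 \cap \cof \omega$, as every such model does.
By~\cite{fms}, each nonempty $r \subset \omega$ has the form $\{ n \mid S_n \cap \delta \text{ is stationary in } \delta \}$ for some $\delta$ of cofinality $\omega_1$.
So by (P2) the model contains all reals.
Together with Theorem~\ref{theorem.semiproper}, this shows that a supercompact lower bound for \MM\ will need a different model from the one constructed here.

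\end{document}
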